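\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathfrak M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\begin{document}
\title[Additive twists with small $L^1$ norm]{On multiplicative functions whose additive twists have small $L^1$ norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $f$ be a multiplicative function, and put
\[
S_f(\alpha;X)=\sum_{n\le X}f(n)e(n\alpha),\qquad I_f(X)=\int_0^1|S_f(\alpha;X)|\,d\alpha .
\]
If $|f(n)|\le n^{o(1)}$, then $I_f(X)\le X^{1/2+o(1)}$ by Parseval. This paper is about when the exponent $1/2$ can be lowered.

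It cannot be lowered for the divisor function or for the Hecke eigenvalues of a holomorphic cusp form: after earlier work with Goldston \cite{GP}, Pandey \cite{Pa} proved that $I_f(X)\sim C_f\sqrt X$ in these cases. He iterates Voronoi summation in a way that is special to degree two. For cusp forms on $\mathrm{GL}_3$, Miller's pointwise bound \cite{Mi} gives $I_f(X)\ge X^{1/4-o(1)}$, and for $\mathrm{GL}_d$ the exponent $1/(d+3/2)$ is indicated in \cite{PR2}. For the M\"obius and Liouville functions, Pandey and Radziwi\l\l\ \cite{PR1} obtained the exponent $1/4$, improving on \cite{BP,BR}. For the latter function, Krause, Li, Sun and Wang \cite{KLSW} reached $1/3$ along a sequence of $X$.

The exponent can be lowered for characters and their perturbations. A primitive character modulo $Q$ has $I_f(X)\ll Q^{1/2}\log X$, and the indicator of the squarefree numbers has $I_f(X)\asymp X^{1/3}$ \cite{BR}. In the converse direction, Pandey and Radziwi\l\l\ \cite{PR2} showed that a $1$-bounded $f$ with $\sum_{n\le X}|f(n)|^2\gg X$ and $I_f(X)\le\Delta$ pretends to be a character of conductor $O(\Delta^2)$ on the primes in $[\Delta^2,X]$. This has content only when $\Delta$ is at most a small power of $X$. For completely multiplicative $f$ of this kind, Bazin and Klurman \cite{BK} proved that $I_f(X)\ll X^{\eps_0}$ for all $X$ implies $\sum_p|f(p)-\chi(p)p^{it}|/p<\infty$ for some $\chi$ and $t$. Here $\eps_0$ is small. They pose the problem of finding its optimal value, and suggest $1/2$.

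We prove an inverse theorem for every exponent below $1/2$.

\begin{theorem}\label{thm:main}
Let $0<\delta\le 1/2$, $0<\eps\le\delta/10$ and $0<\eta\le\eps/200$. There is a $c>0$ such that the following holds for all large $X$. Let $f$ be multiplicative, with
\begin{equation}\label{eq:hyp}
\max_{n\le X}|f(n)|\le X^c,\qquad \sum_{X^\eta<p\le X^{\eps/100}}\frac{|f(p)|^2}{p}\ge X^{-c},
\end{equation}
and suppose that $I_f(X)\le X^{1/2-\delta}$. Then there are a primitive Dirichlet character $\chi$ of conductor $Q$ and a number $w\in\mathbb C$ such that $Q(1+|w|)\le X^{1-2\delta+\eps}$ and
\begin{equation}\label{eq:concl}
\sum_{X^\eta<p\le X^{\delta-\eps}}\frac{|f(p)-\chi(p)p^w|}{p}\le X^{-c}.
\end{equation}
\end{theorem}

The exponent $1-2\delta$ matches the example of a character. Some lower bound on $f$ is needed, as the indicator of the squares shows. The example $f(n)=n^{-1/\log X}$ shows that $w$ need not be purely imaginary.

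A first consequence is that the exponents found in \cite{Pa} for low moments persist in every degree. Below, $\tau$ is the divisor function.

\begin{corollary}\label{cor:sym}
Let $f$ be multiplicative with $|f(n)|\le\tau(n)^A$ for some $A$. Suppose that $|f(p)|$ has a limiting distribution over the primes, other than the point mass at $0$ or at $1$. Then for $0<s\le2$,
\[
\int_0^1|S_f(\alpha;X)|^s\,d\alpha=X^{s/2+o(1)}.
\]
In particular, for every $k\ge1$ this holds for the coefficients of the $k$th symmetric power $L$-function of a holomorphic Hecke cusp form for $\mathrm{SL}_2(\mathbb Z)$.
\end{corollary}

For a fixed function we obtain a characterization. Call a multiplicative $f$ \emph{admissible} if $|f(n)|\le\tau(n)^A$ for some $A$, and $\sum_{x<p\le x^2}|f(p)|^2/p\gg1$ for large $x$. Every $1$-bounded multiplicative $f$ with $\sum_{n\le x}|f(n)|^2\gg x$ is admissible, since then $\sum_p(1-|f(p)|^2)/p$ converges.

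\begin{corollary}\label{cor:char}
For admissible $f$, the following are equivalent.
\begin{enumerate}
\item $I_f(X)\ll X^{1/2-\delta}$ for some $\delta>0$.
\item $\sum_{p\le x}|f(p)-\chi(p)p^{it}|\ll x^{1-c}$ for some Dirichlet character $\chi$, some $t\in\mathbb R$ and some $c>0$.
\end{enumerate}
\end{corollary}

Thus every $\eps_0<1/2$ works in the theorem of Bazin and Klurman, which answers their question. To compare the characters arising at different scales, the proof of this corollary uses the theorem that no Dirichlet $L$-function vanishes in $\Re s>7/8$, from the recent preprint \cite{OAI} (see also \cite{Liu}). With the same input, Theorem \ref{thm:main} gives $I_f(X)=X^{1/2+o(1)}$ for admissible $f$ with $f(p)=-1$ for all $p$. Theorem \ref{thm:main} and Corollary \ref{cor:sym} do not use \cite{OAI}. We do not obtain asymptotics as in \cite{Pa}, and our $o(1)$ terms are not explicit.

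Here is an outline of the proof. As in \cite{BP}, a small $L^1$ norm places nearly all the $L^2$ mass on a small set $E\subset\T=\mathbb R/\mathbb Z$. Define
\[
U_dv(\beta)=\frac1d\sum_{d\alpha=\beta}v(\alpha),\qquad
\M(q,\Theta)=\bigcup_{(a,q)=1}\Big[\frac aq-\Theta,\frac aq+\Theta\Big]\subset\T .
\]
The $n$th Fourier coefficient of $U_dv$ is the $dn$th coefficient of $v$, so $U_pS_f(\cdot\,;Y)$ is close to $f(p)S_f(\cdot\,;Y/p)$. We shorten the sum repeatedly using primes $P<p\le2P$. At some step the concentration must be lost, and for this to happen the dilates $pE$ must overlap as much as the large sieve permits. The next proposition shows that such overlaps have an arithmetic cause.

\begin{proposition}\label{prop:key}
For each integer $J\ge1$ there is a $c>0$ such that the following holds for all large integers $P$, with $Y=(2P)^J$. Let $E\subset\T$ be a union of arcs $[j/Y,(j+1)/Y)$ with $|E|\le P^{-5}$, and suppose that
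\begin{equation}\label{eq:poor}
|E\cap\M(q,\Theta)|<P^{-1/10}q\Theta
\end{equation}
for all $q\ge1$ and $\Theta\in\{1/Y,2/Y,4/Y,\dots\}$. Then for every $v\ge0$ in $L^2(\T)$ supported on $E$ we have $\sum_{P<p\le2P}U_pv=h_1+h_2$, where $h_1,h_2\ge0$ and
\[
\|h_1\|_1\le P^{9/20}|E|^{1/2}\|v\|_2,\qquad \|h_2\|_2\le P^{1/2-c}\|v\|_2 .
\]
\end{proposition}

The denominators $q$ may be far larger than $\sqrt Y$. On $\M(q,\Theta)$ the operators $U_p$ are diagonalized by characters, and this produces $\chi$. If \eqref{eq:concl} failed, mass would be forced onto the arcs with denominators $qd$, and these are too numerous to fit inside $E$. The deduction of the theorem and its corollaries occupies Section \ref{sec:main}. The proposition is proved in Section \ref{sec:key} by an entropy argument.

Several ideas come from earlier work. Frequencies linked by relations $p\alpha\approx p'\alpha'$ were studied by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}, and lifting them to larger scales is due to Walsh \cite{W1,W2}. In those papers each short interval carries only a few frequencies. Here there are polynomially many, and multiplication by $p$ may be far from injective on them; Section \ref{sec:balance} deals with this. Lower bounds for $L^1$ norms from many rational points go back to Vaughan \cite{V}, and Section \ref{sec:values} develops their use in \cite{PR1,BK}.

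\subsection{Notation and conventions}
We put $e(x)=e^{2\pi ix}$. The measure of $E$ is $|E|$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. The letters $p,\ell$ are reserved for primes, $p\sim P$ stands for $P<p\le2P$, and a star restricts a sum to reduced residues. The \emph{cells of scale} $N$ are the arcs $[j/N,(j+1)/N)$.

Both main proofs argue by contradiction along a sequence $X\to\infty$, and we pass to subsequences freely. We write $A\lesssim B$ if $|A|\le X^{o(1)}B$, and $A\prec B$ if $|A|\le X^{-c}B$ for a fixed $c>0$ and all large $X$. If $A\prec B$ fails, then $|A|\gtrsim B$ along a subsequence. Implied constants may depend on all fixed parameters.

Shannon entropy is denoted by $H$ and is taken to base $P$, so a random prime $p\sim P$ has entropy at most $1$.

\section{Standard technical lemmas}
We begin with the overlap estimate of Duffin and Schaeffer \cite{DS}.

\begin{lemma}\label{lem:overlap}
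If $q\ne q'$, then $|\M(q,\Theta)\cap\M(q',\Theta')|\le8q\Theta q'\Theta'$. Hence if $\cQ$ is a finite set of positive integers, $\nu=\sum_{q\in\cQ}\one_{\M(q,\Theta_q)}$ and $m=\sum_{q\in\cQ}q\Theta_q$, then
\[
\int\nu\le2m,\qquad\int\nu(\nu-1)\le8m^2 .
\]
Also, if $I$ is an interval with $|I|\sum_{q\in\cQ}q\le1$, then
\begin{equation}\label{eq:bessel}
\sum_{q\in\cQ}\sumst_{a(q)}\int_I\Big|v\Big(\frac aq+\theta\Big)\Big|\,d\theta\ll\Big(|I|\sum_{q\in\cQ}q\Big)^{1/2}\|v\|_2 .
\end{equation}
\end{lemma}
\begin{proof}
Say $\Theta\le\Theta'$. If two arcs meet, their centres differ by $k/[q,q']$ with $0<|k|\le2\Theta'[q,q']$. Each $k$ arises from at most $(q,q')$ pairs of arcs, and each pair contributes at most $2\Theta$. This gives the first claims. For \eqref{eq:bessel}, translate $v$ so that $I$ is centred at $0$ and apply Cauchy--Schwarz to $\int|v|\nu$.
\end{proof}

Next is a form of the large sieve for entropy.

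\begin{lemma}\label{lem:sieve}
Let $P\ge6$ divide $N$, and let $(z,p)$ be random, with $z\in\T$ and $p\sim P$. Let $[z]$ be the cell of scale $N$ containing $z$, and $[pz]$ the cell of scale $N/P$ containing $pz$. If $[z]$ takes at most $N/P^2$ values, then
\[
H(p\mid[z])+H([z]\mid[pz],p)\le1+O\Big(\frac{\log\log N}{\log P}\Big).
\]
\end{lemma}
\begin{proof}
Let $x$ be the centre of $[z]$ and $\pi$ its law. Let $x'$ be a conditionally independent copy of $x$ given $([pz],p)$. Then $\|p(x-x')\|\le3P/N$, and by Jensen's inequality the left side is at most
\[
H(x',p\mid x)=\mathbb E\log_P\frac{\sqrt{\pi(x)\pi(x')}}{\Pr(x,x',p)}\le\log_P\sum_{\substack{x,x',p\\ \|p(x-x')\|\le3P/N}}\sqrt{\pi(x)\pi(x')}.
\]
Majorizing by the Fej\'er kernel of order $L=\lfloor N/6P\rfloor$, the last sum is
\[
\ll\frac1L\sum_{p\sim P}\sum_{|n|<L}\Big|\sum_x\sqrt{\pi(x)}\,e(npx)\Big|^2 .
\]
The terms with $n=0$ contribute $O(1)$. A nonzero integer equals $np$ in $O(\log N)$ ways, and $|np|<N/2$. By Parseval on $\mathbb Z/N\mathbb Z$, the other terms therefore contribute $O(P\log N)$.
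\end{proof}

The last lemma is the only place where \cite{OAI} enters.

\begin{lemma}\label{lem:rigid}
Fix $B\ge1$ and $0<c\le1/10$, and let $x$ be large. Let $\xi$ be a character of modulus at most $x^B$, and let $|w|\le x^B$, $|\Re w|\le B/\log x$ and $|\kappa|=1$. If $\sum_{p\sim x}|\xi(p)p^w-\kappa|\le x^{1-c}$, then $\xi$ is principal and $|w|+|\kappa-1|\ll x^{-c/4}$.
\end{lemma}
\begin{proof}
Let $\delta_\xi$ be $1$ if $\xi$ is principal and $0$ otherwise. The zero-free half-plane and the explicit formula for $L(s-w,\xi)$ give, for $x\le y\le2x$,
\[
\sum_{x<p\le y}\xi(p)p^w\log p=\delta_\xi\int_x^yu^w\,du+O(x^{7/8}\log^3x).
\]
Comparing with the case $\xi=1$, $w=0$, we get $\delta_\xi\int_x^yu^wdu=\kappa(y-x)+O(x^{1-c}\log x)$. The choice $y=2x$ shows that $\delta_\xi=1$ and $w\ll1$. Differencing over intervals of length $x^{1-c/2}$ then gives $u^w=\kappa+O(x^{-c/3})$ on all of $[x,2x]$. Hence $w\ll x^{-c/3}$, and the bound for $\kappa-1$ follows.
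\end{proof}

\section{Proof of the main theorem}\label{sec:main}
In this section we take Proposition \ref{prop:key} for granted. Suppose that Theorem \ref{thm:main} is false for some $\delta,\eps,\eta$. Then there is a sequence of $X\to\infty$ and $f=f_X$, satisfying $I_f(X)\le X^{1/2-\delta}$ and \eqref{eq:hyp} with $c=o(1)$, such that the conclusion holds with a fixed $c>0$ along no subsequence. Write $S(Y)=S_f(\cdot\,;Y)$, so that $\|S(Y)\|_2\lesssim\sqrt Y$ for $Y\le X$. By \eqref{eq:hyp} there is an integer $P=X^{\varpi+o(1)}$, with $\eta\le\varpi\le\eps/100$, such that
\[
\Sigma:=\sum_{p\sim P}|f(p)|^2\gtrsim P .
\]

\subsection{Locating mass near rationals}
Put $u=\delta-\varpi/2$. Call a length $Y\le X$ \emph{concentrated} if $S(Y)=g_1+g_2$ with $\|g_1\|_1\lesssim X^{-u}\sqrt Y$ and $\|g_2\|_2\prec\sqrt Y$. The Dirichlet kernel has $L^1$ norm $\lesssim1$, so the largest power of $2P$ not exceeding $X$ is concentrated. The length $1$ is not. Let $J\ge1$ be least such that $Y=(2P)^J$ is concentrated along some subsequence, and pass to that subsequence. Then $Y'=Y/2P$ is concentrated along no subsequence.

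Let $g=S(Y)$ and $V=X^uP^{-1/100}$. Let $E$ be the union of the cells of scale $Y$ on which $\sup|g|>V\sqrt Y$. The large sieve gives $|E|\lesssim V^{-2}$, so
\begin{equation}\label{eq:E}
|E|\le X^{-2\delta+2\varpi}\le P^{-100}.
\end{equation}
Moreover,
\begin{equation}\label{eq:offE}
\int_{\T\setminus E}|g|^2\le V\sqrt Y\|g_1\|_1+\|g\|_2\|g_2\|_2\prec Y .
\end{equation}

Let $B=\sum_{p\sim P}\overline{f(p)}U_p$, and let $\Pi$ be the projection to the frequencies $1\le n\le Y'$. This projection has norm $\lesssim1$ on $L^1$ and on $L^2$. An integer up to $Y$ has $O(1)$ prime factors $p\sim P$, so Cauchy--Schwarz on Fourier coefficients gives
\begin{equation}\label{eq:PiB}
\|\Pi Bv\|_2\lesssim\sqrt P\,\|v\|_2 .
\end{equation}
For the same reason, the $n$th coefficient of $\Pi Bg$ is $\Sigma f(n)+O(X^{o(1)})$ for $n\le Y'$. Therefore $\|S(Y')-\Sigma^{-1}\Pi Bg\|_2\prec\sqrt{Y'}$. Call a function \emph{harmless} if it equals $h'+h''$ with
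\[
\|h'\|_1\lesssim P^{9/20}\sqrt{|E|Y},\qquad\|h''\|_2\prec\sqrt{PY}.
\]
If $\Pi Bg$ were harmless, then $Y'$ would be concentrated, because $\frac9{20}+\frac1{100}<\frac12$. So $\Pi Bg$ is not harmless.

Call $(q,\Theta)$ \emph{rich} if $\Theta\in\{1/Y,2/Y,4/Y,\dots\}$ and \eqref{eq:poor} fails. This forces $q\Theta<1$, and so $q\le Y$. For fixed $\Theta$, apply Lemma \ref{lem:overlap} to the rich $q$. We find
\[
P^{-1/10}m\le\int_E\nu\le|E|^{1/2}(2m+8m^2)^{1/2},
\]
whence $m\le4P^{1/5}|E|$. For each $q$ occurring in a rich pair, let $\Theta_q$ be twice the largest $\Theta$ paired with it, and put $\M_q=\M(q,\Theta_q)$. Summing over $\Theta$,
\begin{equation}\label{eq:M}
M:=\sum_qq\Theta_q\lesssim P^{1/5}|E| .
\end{equation}
Let $\M=\bigcup\M_q$, let $Z$ be the set of points lying in at least two of the $\M_q$, and let $g^{(q)}=g\one_{\M_q\setminus Z}$. Then
\begin{equation}\label{eq:split}
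\begin{split}
Bg={}&B(g\one_{\T\setminus(E\cup\M)})+B(g\one_{E\setminus\M})+B(g\one_Z)\\
&+\sum_q\sum_{\substack{p\sim P\\p\mid q}}\overline{f(p)}U_pg^{(q)}+\sum_qh^{(q)},
\qquad h^{(q)}=\sum_{\substack{p\sim P\\p\nmid q}}\overline{f(p)}U_pg^{(q)}.
\end{split}
\end{equation}

The first four terms are harmless after applying $\Pi$. For the first, use \eqref{eq:offE} and \eqref{eq:PiB}. For the second, let $E_0$ be the union of the cells of $E$ not contained in $\M$. It misses $\M(q,\Theta)$ for every rich pair, so it satisfies \eqref{eq:poor}, and Proposition \ref{prop:key} applies to $|g|\one_{E\setminus\M}$. The third term has $L^1$ norm $\lesssim PM\sqrt Y$, since $|Z|\le8M^2$. The fourth has $L^1$ norm $\lesssim\|g\one_\M\|_1\lesssim\sqrt{MY}$. Both bounds suffice by \eqref{eq:E} and \eqref{eq:M}.

Suppose that $\sum_q\|h^{(q)}\|_2^2\prec PY$. The function $h^{(q)}$ is supported on $\M(q,2P\Theta_q)$. Away from the overlaps of these sets, $\sum_qh^{(q)}$ has $L^2$ norm $\prec\sqrt{PY}$. On the overlaps it has $L^1$ norm $\ll\sqrt{PY}\cdot PM$, by Cauchy--Schwarz and Lemma \ref{lem:overlap}. The fifth term of \eqref{eq:split} would then be harmless too. So we may assume that
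\begin{equation}\label{eq:large}
\sum_q\|h^{(q)}\|_2^2\gtrsim PY .
\end{equation}
In particular $E$ is nonempty, and $Y\ge1/|E|$.

\subsection{Finding a character}
Cut $\M_q$ into the pieces $\{a/q\pm\theta:\Theta<\theta\le2\Theta\}$, where $\Theta=2^j/Y$ with $j\in\mathbb Z$ and $X^{-3}\le\Theta\le\Theta_q/2$, and a remainder on which $|\theta|<2X^{-3}$. The remainders contribute $\lesssim P$ to \eqref{eq:large}, since $\|g\|_\infty\lesssim Y$ and $\sum q\le Y$. So \eqref{eq:large} remains true when each $g^{(q)}$ is restricted to the piece given by one $\Theta$ and one sign, and $q$ runs over the moduli with $\Theta_q\ge2\Theta$. The two signs are treated alike, and we take the plus sign. Put
\begin{gather*}
G_v(q;\chi,t)=\sumst_{a(q)}\chi(a)\int_\Theta^{2\Theta}v\Big(\frac aq+\theta\Big)\Big(\frac\theta\Theta\Big)^{-1/2+it}d\theta,\\
A(\chi,t)=\sum_{p\sim P}\overline{f(p)}\chi(p)p^{-1/2+it}\lesssim\sqrt P .
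\end{gather*}
For $p\nmid q$, multiplication by $p$ acts on the coordinates $(a,\theta)$ as a translation of the group $(\mathbb Z/q\mathbb Z)^\times\times\mathbb R_{>0}$. The image arcs around distinct fractions are disjoint, since $4Pq\Theta<1$. By Plancherel on this group,
\begin{equation}\label{eq:planch}
\sum_q\frac1{\varphi(q)\Theta}\sum_{\chi(q)}\int_{\mathbb R}|G_{g^{(q)}}(q;\chi,t)|^2\,dt\ll\sum_q\|g^{(q)}\|_2^2\lesssim Y,
\end{equation}
while the same expression with $|A(\chi,t)|^2$ inserted is $\gtrsim PY$. Each $g^{(q)}$ is the restriction of $g$ to $X^{O(1)}$ intervals, so $G_{g^{(q)}}\ll X^{O(1)}/|t|$ by partial integration. It follows that, for a suitable constant $C$, the pairs $(\chi,t)$ with
\begin{equation}\label{eq:exc}
|t|\le X^C,\qquad|A(\chi,t)|\gtrsim\sqrt P
\end{equation}
contribute $\gtrsim Y$ to the left side of \eqref{eq:planch}.

Replacing $\chi$ by the primitive character inducing it changes $A$ by $O(1)$. Gallagher's hybrid large sieve \cite{Ga} states that
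\[
\sum_{r\le R}\ \sum_{\chi(r)\ \mathrm{primitive}}\int_{-T}^T\Big|\sum_{n\le N}a_n\chi(n)n^{it}\Big|^2dt\ll(R^2T+N)\sum_{n\le N}|a_n|^2\qquad(T\ge1).
\]
Apply it to $A^k$, with $k$ fixed and $P^k\ge X^{C+2}$. The right side is $\lesssim P^k$, so the primitive pairs of conductor at most $X$ satisfying \eqref{eq:exc} have total measure $\lesssim1$. Hence there are a primitive $\chi$, of conductor $Q$ say, and a real $t$ such that
\begin{equation}\label{eq:onechar}
\sum_{q:\,Q\mid q}\frac{|G_{g^{(q)}}(q;\chi,t)|^2}{q\Theta}\gtrsim Y .
\end{equation}

Fix $\chi,t,\Theta$. Write $\psi(n)=\chi(n)n^{it}$, and $G(q)=G_g(q;\chi,t)$ for every multiple $q$ of $Q$. Call a nonempty set $\cQ$ of multiples of $Q$ \emph{heavy} if
\[
m(\cQ):=\Theta\sum_{q\in\cQ}q\le X^{-\eps/2},\qquad\sum_{q\in\cQ}|G(q)|\gtrsim\sqrt{Ym(\cQ)} .
\]

\begin{lemma}\label{lem:heavy}
There is a heavy set, every heavy set has $m(\cQ)\lesssim|E|$, and
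$Q(1+|t|)\le X^{1-2\delta+3\varpi}$.
\end{lemma}
\begin{proof}
For a set $\cQ$ write $m=m(\cQ)$ and $\nu=\sum_{q\in\cQ}\one_{\M(q,2\Theta)}$. Sorting the terms of \eqref{eq:onechar} dyadically by $|G_{g^{(q)}}|/q\Theta$ gives a set $\cQ$ with $m\le M$ and $\sum_\cQ|G_{g^{(q)}}|\gtrsim\sqrt{Ym}$. Replacing $g^{(q)}$ by $g$ costs at most $\int_Z|g|\nu$. With $\nu_0=\sum_q\one_{\M_q}$ we have $\nu^2\le2\nu(\nu_0-1)$ on $Z$, so $\int_Z\nu^2\ll mM$ by Lemma \ref{lem:overlap}. The cost is thus $\prec\sqrt{Ym}$, and $\cQ$ is heavy.

Partial integration, \eqref{eq:bessel} and $\|g'\|_2\lesssim Y^{3/2}$ give
\[
(1+|t|)\sum_{q\in\cQ}|G(q)|\ll\sum_{q\in\cQ}\sumst_{a(q)}\int_\Theta^{2\Theta}(|g|+\Theta|g'|)\Big(\frac aq+\theta\Big)d\theta\lesssim(1+Y\Theta)\sqrt{Ym}.
\]
So for $q$ in this set, $Q(1+|t|)\lesssim q(1+Y\Theta)\le q\Theta_qY\le MY$. The third claim now follows from \eqref{eq:E} and \eqref{eq:M}.

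Finally, any heavy set has $\int\nu^2\ll m$ and $\int_E\nu^2\le|E|+2\int\nu(\nu-1)\ll|E|+m^2$. By \eqref{eq:offE}, $\sqrt{Ym}\lesssim\int_E|g|\nu\lesssim\sqrt{Y(|E|+m^2)}$, and so $m\lesssim|E|$.
\end{proof}

\subsection{The values of $f$ at primes}\label{sec:values}
Among heavy sets along all subsequences, choose $\cQ$ so that $\lim\log m(\cQ)/\log X$ is within $\eta$ of its supremum. Put $m=m(\cQ)$ and $D=X^{\delta-\eps/2}$. We claim that
\begin{equation}\label{eq:nosat}
\sum_{X^\eta<k\le D}\frac1k\sum_{q\in\cQ}|G(qk)|\prec\sqrt{Ym}.
\end{equation}
Otherwise, by the divisor bound, there is a $K\in[X^\eta,D]$ such that the set $\cQ'=\{qk:q\in\cQ,\,k\sim K\}$ has $\sum_{\cQ'}|G|\gtrsim K\sqrt{Ym}$ along a subsequence. By Lemma \ref{lem:heavy} and \eqref{eq:E}, $m(\cQ')\ll K^2m\lesssim X^{-\eps+2\varpi}$, so $\cQ'$ is heavy. But \eqref{eq:bessel} forces $m(\cQ')\gtrsim K^2m$, against the choice of $\cQ$.

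For $1\le x\le D$, define
\begin{gather*}
G(q;x)=\sumst_{a(q)}\chi(a)\int_{x\Theta}^{2x\Theta}S_f\Big(\frac aq+\theta;\frac Yx\Big)\Big(\frac\theta\Theta\Big)^{it}\Big(\frac{x\Theta}\theta\Big)^{1/2}d\theta,\\
F(x)=\sum_{q\in\cQ}\xi_qG(q;x)\Big/\sum_{q\in\cQ}|G(q)|,
\end{gather*}
where $|\xi_q|=1$ and $\xi_qG(q)=|G(q)|$. Then \eqref{eq:bessel} gives
\begin{equation}\label{eq:F}
F(x)\lesssim1,\qquad F(x')-F(x)\lesssim\sqrt h\quad\text{if }x'=x(1+O(h)),\ X^{-\eta}\le h\le o(1).
\end{equation}
Indeed, passing from $x$ to $x'$ changes $S(Y/x)$ by $\lesssim\sqrt{hY/x}$ in $L^2$, the weight by a factor $1+O(h)$, and the range of integration by intervals of length $O(hx\Theta)$.

Let $\mathcal D$ be the set of squarefree $d\le D$ whose prime factors all exceed $X^\eta$. Take $d\in\mathcal D$ coprime to $q$. Sort the fractions $b/qd$ with $(b,q)=1$ first by their reduced denominator, and then by $b\bmod q$. This gives
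\[
\sum_{k\mid d}\chi(d/k)G(qk)=\sumst_{a(q)}\chi(a)\int_{d\Theta}^{2d\Theta}U_dg\Big(\frac aq+\theta\Big)\Big(\frac\theta{d\Theta}\Big)^{-1/2+it}d\theta .
\]
By multiplicativity $U_dg=f(d)S(Y/d)+r_d$, where $r_d$ involves only frequencies $n\le Y/d$ with $(n,d)>1$. Thus $\|r_d\|_2^2\lesssim X^{-\eta}Y/d$, and
\[
|f(d)G(q;d)-\psi(d)G(q)|\le\sum_{k\mid d,\ k>1}|G(qk)|+\sumst_{a(q)}\int_{d\Theta}^{2d\Theta}\Big|r_d\Big(\frac aq+\theta\Big)\Big|\,d\theta .
\]
By \eqref{eq:bessel}, the last term sums over $q$ to $\lesssim X^{-\eta/2}\sqrt{Ym}$. Also by \eqref{eq:bessel}, the left side sums over the $q\in\cQ$ with $(q,d)>1$ to $\lesssim\sqrt{Ym_d}$, where $m_d=\Theta\sum_{q\in\cQ,\,(q,d)>1}q$. Each $q\in\cQ$ has $O(1)$ prime factors above $X^\eta$, so $\sum_{d\in\mathcal D}m_d/d\lesssim X^{-\eta}m$. Combining these bounds with \eqref{eq:nosat}, we obtain
\begin{equation}\label{eq:star}
\sum_{d\in\mathcal D}\frac{|f(d)F(d)-\psi(d)|}d\le h^4,\qquad h=X^{-c_0},
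\end{equation}
for some fixed $0<c_0\le\eta/40$.

It remains to show that $F$ is nearly a power. Let $x,y\ge X^\eta$ with $xy\le b:=D/4$. By the prime number theorem in short intervals \cite[Chapter 10]{IK}, the pairs of primes $p\in(x,x+hx]$, $p'\in(y,y+hy]$ have $\sum1/pp'\gtrsim h^2$. The $d$ for which the numerator in \eqref{eq:star} exceeds $h$ have $\sum1/d\le h^3$. So we can choose distinct $p,p'\nmid Q$ such that this numerator is at most $h$ for each of $d=p,p',pp'$. Then $|F(p)|,|F(p')|\gtrsim1$ and $F(pp')-F(p)F(p')\lesssim h$. With $\sigma=h^{1/6}$, \eqref{eq:F} now gives
\begin{equation}\label{eq:hom}
|F(x)|\gtrsim1,\qquad F(xy)=F(x)F(y)(1+O(\sigma^2)).
\end{equation}

For $X^\eta\le x\le X^{\delta-\eps}$, apply \eqref{eq:hom} to $x$ and to $xe^\sigma$, both with $y=be^{-\sigma}/x$. We get
\[
F(xe^\sigma)=\zeta F(x)(1+O(\sigma^2)),\qquad\zeta=F(b)/F(be^{-\sigma}).
\]
By \eqref{eq:F}, $\zeta=e^{-\omega\sigma}$ for some $\omega\lesssim\sigma^{-1/2}$. Iterating $O(\sigma^{-1}\log X)$ times and interpolating by \eqref{eq:F}, we find that $F(x)=Cx^{-\omega}(1+O(\sigma^{1/3}))$ on this range, with $C$ independent of $x$. The case $x=y=X^\eta$ of \eqref{eq:hom} shows that $C=1+O(\sigma^{1/3})$. Therefore
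\[
f(p)-\psi(p)p^\omega\lesssim|f(p)F(p)-\psi(p)|+\sigma^{1/3}\qquad(X^\eta<p\le X^{\delta-\eps}).
\]
By \eqref{eq:star}, \eqref{eq:concl} holds with $w=it+\omega$ and a fixed $c>0$. Since $|\omega|\le X^\eta$, Lemma \ref{lem:heavy} gives $Q(1+|w|)\le X^{1-2\delta+\eps}$. This contradiction proves Theorem \ref{thm:main}.

\subsection{The corollaries}
Let $f$ be admissible, and let $X$ be large with $I_f(X)\le X^{1/2-\delta}$. Theorem \ref{thm:main} applies with $\eps=\delta/10$ and $\eta=\eps/200$, and gives a pair $\chi_X,w_X$. By \eqref{eq:concl} and the two conditions of admissibility, $\Re w_X\ll1/\log X$. Lemma \ref{lem:rigid} with $\kappa=-1$ then rules out $f(p)\equiv-1$, as asserted in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:sym}]
The function $f$ is admissible. Suppose that $I_f(X)\le X^{1/2-\delta}$ for arbitrarily large $X$. For $x=X^\eta$ and for $x=X^{2\eta}$, \eqref{eq:concl} shows that $|f(p)|=x^{\Re w_X}+o(1)$ for almost all $p\sim x$. The limiting distribution is then a point mass at some $\kappa$ with $\kappa=\kappa^2$, which was excluded. This proves the case $s=1$, and the others follow from H\"older and Parseval. Symmetric powers satisfy the hypotheses by Deligne's bound and the Sato--Tate theorem \cite{BGHT}.
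\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
Assume (1), and let $X$ run over large powers of $2$. Compare \eqref{eq:concl} for $X$ and $2X$ on the primes $p\sim X^{2\eta}$. Lemma \ref{lem:rigid}, with $\xi=\chi_X\overline{\chi_{2X}}$ and $\kappa=1$, gives $\chi_X=\chi_{2X}$ and $w_X-w_{2X}\ll X^{-c'}$ for some $c'>0$. So $\chi_X$ is eventually a fixed $\chi$, and $w_X=it+O(X^{-c'})$ for a fixed real $t$. Now (2) follows from \eqref{eq:concl}.

Assume (2), and write $f=\psi*r$ with $\psi(n)=\chi(n)n^{it}$. Then $|r(n)|\le n^{o(1)}$, and the Euler product shows that $\sum|r(n)|^2n^{c'-1}<\infty$ for some $c'>0$. We have $S_f(\alpha;X)=\sum_dr(d)S_\psi(d\alpha;X/d)$, and $I_\psi(Y)\ll\log^2(2Y)$ by partial summation. The terms with $d\le X^{1/4}$ therefore have $L^1$ norm at most $X^{1/4+o(1)}$. The rest has squared $L^2$ norm at most
\[
\sum_{n\le X}\tau(n)\sum_{d\mid n,\ d>X^{1/4}}|r(d)|^2\le X^{1-c'/4+o(1)}.\qedhere
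\]
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}
Fix $J$, and suppose that the proposition fails along a sequence $P\to\infty$, $c\to0$. Put $X=Y$. The set $E$ is nonempty, so $J\ge5$.

All random variables below take $P^{O(1)}$ values. We say that $A$ \emph{determines} $B$ if $H(B\mid A)=o(1)$. This is so if, outside an event of probability $o(1)$, each value of $A$ leaves $O(1)$ possibilities for $B$. We use two general facts.
\begin{itemize}
\item[(a)] If each of $A,B$ determines $C$, and $(A,B)$ determines $D$, then $H(C)+H(D)\le H(A)+H(B)+o(1)$. This is submodularity.
\item[(b)] Let $p\sim P$ and $H(p\mid A)=1-o(1)$. Then the same holds after conditioning on any event of probability $\gg1$. Also, a set of $O(1)$ primes depending only on $A$ contains $p$ with probability $o(1)$.
\end{itemize}
Both parts of (b) follow from $H(p\mid A)\le\Pr(\Omega)H(p\mid A,\Omega)+1-\Pr(\Omega)+o(1)$, valid for any event $\Omega$.

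A \emph{pair of scale} $N$ is a random $(z,p)$ with $z\in\T$ and $p\sim P$. If $d$ is a product of $j$ primes from $(P,2P]$, we regard $dz$ as having scale $N/P^j$, and write $[dz]$ for the cell of that scale containing it. Thus $([dz],p)$ determines $[pdz]$. Moving $z$ by $O(1/N)$ changes the entropies of these cells by $o(1)$. We also have:
\begin{itemize}
\item[(c)] If $(d,d')=1$ and $dd'=o(N)$, then $(d,d',[dz],[d'z])$ determines $[z]$.
\end{itemize}
Indeed, the difference of two candidates for $z$ is within $O(1/N)$ of fractions with denominators $d$ and $d'$. These fractions must coincide, so they are integers.

Define
\[
\cE(z,p)=2H([z],p)-H([z])-H([pz]).
\]
Up to $o(1)$ this equals $H(p\mid[z])+H([z]\mid[pz],p)+H(p\mid[pz])$. So whenever Lemma \ref{lem:sieve} applies,
\begin{equation}\label{eq:Ebound}
\cE(z,p)\le1+H(p\mid[pz])+o(1)\le2+o(1).
\end{equation}
A \emph{pair on} $E$ is a pair of scale $Y$ in which $z$ is the centre of a cell of $E$. Since $|E|\le P^{-5}$, Lemma \ref{lem:sieve} applies to such a pair, and also to $(p'z,p)$ for any random $p'\sim P$.

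Given a pair, we always let $p_1,p_2,\dots$ be copies of $p$ such that $p,p_1,p_2,\dots$ are conditionally independent and identically distributed given $z$. We call the pair
\begin{itemize}
\item \emph{saturated} if $\cE(z,p)\ge2-o(1)$,
\item \emph{diffuse} if $\Pr(p=p_1)=o(1)$,
\item \emph{balanced} if $H(p\mid[z])$ and $H(p\mid[pz])$ are both $1-o(1)$.
\end{itemize}

\subsection{A saturated pair}
Form a bipartite multigraph between the cells $x\subset E$ of scale $Y$ and the cells $y$ of scale $Y/P$, with an edge $\mathbf e=(x,y,p)$ whenever $p\sim P$ and $px$ meets $y$. Consider any nonempty subgraph, and let $\Lambda$ be the norm of its biadjacency matrix. Take nonnegative unit singular vectors $(a_x)$, $(b_y)$ for $\Lambda$, and choose $\mathbf e$ with probability $a_xb_y/\Lambda$. The marginals of $x$ and $y$ are $a_x^2$ and $b_y^2$, so
\begin{equation}\label{eq:parry}
\Pr(\mathbf e\mid x)\Pr(\mathbf e\mid y)=\Lambda^{-2}.
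\end{equation}
Letting $z$ be the centre of $x$, we obtain a pair on $E$ with $\cE(z,p)=2\log_P\Lambda+o(1)$. By \eqref{eq:Ebound}, $\Lambda\lesssim P$.

In the full graph we thus have $\sum_y\deg(y)^2\lesssim P^2Y|E|$. So the union $E'$ of the cells $y$ of degree greater than $P^{8/5}$ has $|E'|\lesssim P^{-1/5}|E|$. Let $h=\sum_{p\sim P}U_pv$. The function $U_p(v\one_x)$ is supported on $px$ and has $L^2$ norm $p^{-1/2}\|v\one_x\|_2$, so
\[
\|h\one_y\|_2\le P^{-1/2}\sum_{\mathbf e=(x,y,p)}\|v\one_x\|_2 .
\]
Hence $\|h\|_2\lesssim\sqrt P\|v\|_2$, and $h_1=h\one_{E'}$ has $\|h_1\|_1\lesssim P^{2/5}|E|^{1/2}\|v\|_2$, which is acceptable. The remainder $h_2$ has $\|h_2\|_2\le P^{-1/2}\Lambda\|v\|_2$, where $\Lambda$ now belongs to the subgraph with the cells of $E'$ deleted. Since the proposition fails, $\Lambda\gtrsim P$, and the corresponding pair is saturated.

It is also diffuse. Outside an event of probability $P^{-1/5}$ we have $\Pr(\mathbf e\mid y)\ge P^{-9/5}$, and then $\Pr(\mathbf e\mid x)\lesssim P^{-1/5}$ by \eqref{eq:parry}. Each $(x,p)$ belongs to $O(1)$ edges, so $\Pr(p=p_1)\ll\mathbb E\Pr(\mathbf e\mid x)=o(1)$.

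\subsection{A balanced pair}\label{sec:balance}
In a saturated pair, each $z$ might use only a small part of the primes. The following operation enlarges that part without leaving $E$. Given a pair $(z,p)$ on $E$, let $p'$ be conditionally independent of $(z,p)$ given $[pz]$, and such that $([pz],p')$ has the law of $([pz],p_1)$.

\begin{lemma}\label{lem:op}
If $(z,p)$ is a saturated diffuse pair on $E$, then so is $(z,p')$. Moreover $(pz,p')$ is saturated, and $H(p'\mid z)\ge H(p_1\mid[pz])$.
\end{lemma}
\begin{proof}
Each of $([pz],p_1)$ and $([p_1z],p)$ determines $[pp_1z]$. By (c) and diffuseness, together they determine $(z,p,p_1)$. They have the same law, so (a) gives
\[
2H([pz],p_1)-H([pp_1z])\ge H(z,p,p_1)-o(1)=2H(z,p)-H(z)-o(1).
\]
Subtracting $H([pz])$ shows that $(pz,p_1)$ is saturated, and hence so is $(pz,p')$.

We now multiply by $p$ and $p'$ in the opposite order. By the definition of $p'$,
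\[
H(z,p)+H(p'\mid[pz])=H(z,p,p')\le H(z,p')+H(p\mid[p'z]).
\]
Doubling, and subtracting $H(z)+H([pp'z])$, gives
\[
\cE(z,p)+\cE(pz,p')\le\cE(z,p')+\cE(p'z,p).
\]
The left side is at least $4-o(1)$, and $\cE(p'z,p)\le2+o(1)$ by \eqref{eq:Ebound}. So $(z,p')$ is saturated.

The conditional law of $p'$ given $z$ is obtained from that of $p$ given $z$ by taking two conditional expectations, first on $[pz]$ and then on $z$. This does not increase its mean squared $\ell^2$ norm, so $(z,p')$ is diffuse. Finally, $H(p'\mid z)\ge H(p'\mid z,p)=H(p_1\mid[pz])$.
\end{proof}

\begin{lemma}\label{lem:bal}
Along a subsequence there is a pair $(z,p)$ on $E$ such that $(z,p)$ and $(pz,p')$ are balanced.
\end{lemma}
\begin{proof}
Let $\theta$ be the supremum of $\lim H(p\mid z)$ over saturated diffuse pairs on $E$, along all subsequences. By a diagonal argument it is attained, and we take a pair attaining it. Lemma \ref{lem:op} shows that $H(p_1\mid[pz])\le\theta+o(1)$, and \eqref{eq:Ebound} shows that $H(p\mid[pz])=1-o(1)$. Fix $k$, and put $\mathbf p=(p_1,\dots,p_k)$. Then
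\begin{align*}
H(p\mid\mathbf p)\ge H(p\mid\mathbf p,[pz])&=H(p\mid[pz])+H(\mathbf p\mid p,[pz])-H(\mathbf p\mid[pz])\\
&\ge H(p\mid[pz])+kH(p_1\mid z)-kH(p_1\mid[pz])\ge1-o(1).
\end{align*}
This holds for every fixed $k\ge0$, so exchangeability and the chain rule give $H(\mathbf p)=k-o(1)$. On the other hand,
\[
H(\mathbf p)\le H(z)+H(\mathbf p\mid z)\le J+k\theta+o(1).
\]
Since $k$ is arbitrary, $\theta=1$. Thus $(z,p)$ is balanced, and $H(p'\mid[pz])\ge H(p_1\mid z)=1-o(1)$. Finally $H(p'\mid[pp'z])=1-o(1)$ by \eqref{eq:Ebound}, because $(pz,p')$ is saturated.
\end{proof}

\subsection{Lifting to a larger scale}
We next make the scale an arbitrarily large power of $P$, with a bound on the entropy that does not depend on this power.

\begin{lemma}\label{lem:lift}
Fix $m\ge2$, and let $N=YP^{m-1}$. There is a balanced pair $(\gamma,p)$ of scale $N$, with $\gamma$ the centre of a cell and $H(\gamma)\le3J$, and there is an integer $n\asymp N/Y$ such that $n\gamma$ always lies within $O(1/Y)$ of $E$.
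\end{lemma}
\begin{proof}
Take $(z,p)$ and $p'$ from Lemma \ref{lem:bal}. Let $y=[pz]$, let $\beta\in[0,1)$ be its centre, and let $y'=[p'\beta]$, a cell of scale $Y/P^2$. For $1\le i\le m$, let $(z_i,\ell_i,y)$ have the law of $(z,p,y)$, with $p'$ and all the $(z_i,\ell_i)$ conditionally independent given $y$. Put $L=(\ell_1,\dots,\ell_m)$ and $q=\ell_1\cdots\ell_m$.

We have $\ell_iz_i=\beta+j_i+O(P/Y)$ with integers $j_i$. By (b), the $\ell_i$ are distinct with probability $1-o(1)$. In that case choose $j$ with $j\equiv j_i\pmod{\ell_i}$ for all $i$, and set $\gamma=(\beta+j)/q\in\T$, so that
\begin{equation}\label{eq:crt}
(q/\ell_i)\gamma=z_i+O(1/Y)\qquad(1\le i\le m).
\end{equation}
Otherwise set $\gamma=0$. Lemma \ref{lem:sieve} gives $H(z_i\mid y,\ell_i)=o(1)$. Hence
\begin{equation}\label{eq:lift1}
H(\gamma\mid L)\le H(y)+o(1)\le J,\qquad H(p'\mid\gamma,L)\ge H(p'\mid y)=1-o(1).
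\end{equation}

We claim that $(y',L)$ determines $[p'\gamma]$. We have
\[
H(\ell_i\mid[p'z_i])\ge H(\ell_i\mid z_i,p')\ge H(\ell_i\mid z_i)+H(p'\mid z_i,\ell_i)-1=1-o(1).
\]
By Lemma \ref{lem:sieve} for the pair $(p'z_i,\ell_i)$, the cell $[p'z_i]$ is determined by $([\ell_ip'z_i],\ell_i)$, and so by $(y',\ell_i)$. Given $L$ and all the $[p'z_i]$, \eqref{eq:crt} shows that two candidates for $p'\gamma$ differ by some $\xi$ with $\|(q/\ell_i)\xi\|\ll P/Y$ for all $i$. Then $\xi=(j'+\rho)/q$ with $j'\in\mathbb Z$ and $\rho\ll P^2/Y$, and $\|j'/\ell_i\|\ll P/Y$ for all $i$. This forces $q\mid j'$, so $\|\xi\|\ll P/N$. The claim follows, and it gives
\begin{equation}\label{eq:lift2}
\begin{split}
H(p'\mid[p'\gamma],L)+o(1)&\ge H(p'\mid y',L)\ge H(p',L\mid y')-m\\
&\ge H(p'\mid y')+H(L\mid p',y)-m=1-o(1).
\end{split}
\end{equation}

By \eqref{eq:lift1}, \eqref{eq:lift2} and Markov's inequality, we can condition on one value of $L$, with distinct entries, for which $(\gamma,p')$ is balanced and $H(\gamma)\le3J$. Move $\gamma$ to the centre of its cell, and take $n=q/\ell_1$.
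\end{proof}

\subsection{Conclusion of the proof}
Let $k=7J$, $R=P^{k+1}$ and $k'=2k+2$. Apply Lemma \ref{lem:lift} with $m=6k+10$, and put $d_j=p_1\cdots p_j$. Every balanced pair $(\gamma,p)$ of scale $N$, with $\gamma$ the centre of a cell, satisfies
\begin{equation}\label{eq:KV}
H([d_j\gamma])\le H(\gamma)+o(1)\qquad(1\le j\le k').
\end{equation}
This is an analogue of an inequality of Kaimanovich and Vershik \cite{KV}. For $j=1$ it holds because $H([p\gamma])+1-o(1)\le H([p\gamma],p)\le H(\gamma)+1$. For the inductive step, each of $([d_j\gamma],p_{j+1})$ and $([p_{j+1}\gamma],d_j)$ determines $[d_{j+1}\gamma]$. By (b) and (c), together they determine $(\gamma,d_j,p_{j+1})$, which has entropy $H(\gamma)+j+1-o(1)$. So (a) gives
\[
H([d_{j+1}\gamma])+H(\gamma)\le H([d_j\gamma])+H([p\gamma])+o(1),
\]
and \eqref{eq:KV} follows.

Call $\gamma$ \emph{major} if $\gamma=a/r+t/N$ with $(a,r)=1$, $1\le r\le R$ and $|t|\le R$. Such a representation is unique. If $[d\gamma]=[d'\gamma]$ for two distinct products $d,d'$ of $k$ primes, then $\|(d-d')\gamma\|\le P^k/N$, so $\gamma$ is major. Therefore
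\[
3J+o(1)\ge H([d_k\gamma]\mid\gamma)\ge k\Pr(\gamma\text{ is not major})-o(1),
\]
and $\gamma$ is major with probability at least $1/2$. Condition on this event. By (b) the new pair is balanced, so it too satisfies \eqref{eq:KV}.

Let $d=d_{k'}$, and let $T$ be the least power of $2$ with $T\ge\max(1,|t|)$, so that $H(T)=o(1)$. Every point of $[d\gamma]$ is within $O(P^{k'}R/N)=o(R^{-2})$ of $da/r$, so this cell fixes the fraction $da/r$. By (b), $(d,r)=1$ with probability $1-o(1)$. Thus $[d\gamma]$ determines $(r,T)$. Given $\gamma$ and $[d\gamma]$, the integer $d$ lies in one class modulo $r$ and in an interval of length $O(P^{k'}/T)$. As $rT\le2P^{k'}$, this leaves $O(P^{k'}/rT)$ values of $d$. Hence \eqref{eq:KV} gives
\[
H(\gamma)+o(1)\ge H(r,T)+H([d\gamma]\mid\gamma)\ge H(r,T)+\mathbb E\log_P(rT)-o(1),
\]
that is, $H(\gamma\mid r,T)\ge\mathbb E\log_P(rT)-o(1)$. So some value of $(r,T)$ arises from $\gtrsim rT$ values of $\gamma$.

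For each of these values, the point $n\gamma=na/r+nt/N$ is within $O(1/Y)$ of a cell of $E$. For fixed $a$, the numbers $nt/N$ are $O(T/Y)$ and are $\gg1/Y$ apart. The fraction $na/r$ reduces to $b/r'$ with $r'=r/(r,n)$, and each $b$ comes from at most $r/r'$ values of $a$. Taking $\Theta=CT/Y$, with $C$ a large fixed power of $2$, we conclude that
\[
\sumst_{b(r')}\int_{-\Theta}^\Theta\one_E\Big(\frac b{r'}+\theta\Big)\,d\theta\gtrsim r'\Theta .
\]
If $2r'\Theta>1$, the left side is at most $4r'\Theta|E|$, which contradicts $|E|\le P^{-5}$. Otherwise it equals $|E\cap\M(r',\Theta)|$, which contradicts \eqref{eq:poor}. This proves Proposition \ref{prop:key}.

\begin{thebibliography}{99}
\bibitem{BP} A. Balog and A. Perelli, \emph{On the $L^1$ mean of the exponential sum formed with the M\"obius function}, J. London Math. Soc. 57 (1998), 275--288.
\bibitem{BR} A. Balog and I. Z. Ruzsa, \emph{On the exponential sum over $r$-free integers}, Acta Math. Hungar. 90 (2001), 219--230.
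\bibitem{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011), 29--98.
\bibitem{BK} P. Bazin and O. Klurman, \emph{The inverse Littlewood problem for multiplicative functions}, arXiv:2611.24117.
\bibitem{DS} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.
\bibitem{Ga} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970), 329--339.
\bibitem{GP} D. A. Goldston and M. Pandey, \emph{On the $L^1$ norm of an exponential sum involving the divisor function}, Arch. Math. 112 (2019), 261--268.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.
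\bibitem{KLSW} B. Krause, J. Li, Y.-C. Sun and H. Wang, \emph{On the lower bound for the $L^1$ norm of Liouville exponential sums. II}, arXiv:2611.10790.
\bibitem{Liu} B. Liu, \emph{Improved zero-free half-planes for the quasi-Riemann hypothesis}, arXiv:2610.12234.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020), 1--58.
\bibitem{Mi} S. D. Miller, \emph{Cancellation in additively twisted sums on $GL(n)$}, Amer. J. Math. 128 (2006), 699--729.
\bibitem{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.
\bibitem{Pa} M. Pandey, \emph{On the distribution of additive twists of the divisor function and Hecke eigenvalues}, arXiv:2110.03202.
\bibitem{PR1} M. Pandey and M. Radziwi\l\l, \emph{$L^1$ means of exponential sums with multiplicative coefficients. I}, arXiv:2307.10329.
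\bibitem{PR2} M. Pandey and M. Radziwi\l\l, \emph{$L^1$ means of exponential sums with multiplicative coefficients. II}, arXiv:2510.20194.
\bibitem{V} R. C. Vaughan, \emph{The $L^1$ mean of exponential sums over primes}, Bull. London Math. Soc. 20 (1988), 121--123.
\bibitem{W1} M. N. Walsh, \emph{Local uniformity through larger scales}, arXiv:2102.05564.
\bibitem{W2} M. N. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, arXiv:2310.07873.
\end{thebibliography}
\end{document}
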